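\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{hypothesis}[equation]{Hypothesis}

\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}

\begin{document}

\begin{abstract}
Over every field we construct a finitely generated noetherian domain of
finite Gelfand-Kirillov dimension which is not finitely presented. In
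particular, a finitely generated noetherian ring need not be finitely
presented. The examples are skew Laurent rings over infinite affine
blowups, and the same construction separates all of the homological
finiteness conditions $\FP_n$.
\end{abstract}

\title{Infinitely presented noetherian algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16P40, 16S15, 16S35, 16P90, 14A22}

\keywords{Noetherian algebra, finite presentation, skew Laurent ring,
strongly noetherian, infinite affine blowup, Mordell-Lang theorem}

\maketitle

\section{Introduction}
\label{sec1}

An algebra over a field $k$ is \emph{affine} if it is finitely generated,
and \emph{finitely presented} if, in addition, finitely many relations
suffice to define it. By the Hilbert basis theorem, a commutative affine
algebra is both noetherian and finitely presented. It is an old problem
whether a noncommutative affine algebra which is noetherian must be finitely
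presented. This is so for connected graded algebras, whose relations are
counted by $\Tor_2(k,k)$. It is therefore so for filtered algebras with a
connected noetherian associated graded ring, a class which includes most of
the standard examples.

The example of Resco and Small \cite{RS} gives a negative answer over one
special kind of base field. It is built from a purely inseparable extension
of $k$ of infinite degree, and it ceases to be noetherian when $k$ is
enlarged. As far as we know, the problem has remained open over
algebraically closed fields, and for finitely generated rings.

The purpose of this article is to settle the problem over every field. Our
examples are skew Laurent rings $R[t^{\pm1};\sigma]$ with $R$ commutative.
Rogalski and Zhang \cite[Theorem 1.2]{RZ} studied the semiprime connected
graded algebras, generated in degree one, whose graded ring of fractions has
this form. They showed that such an algebra agrees in large degree with a
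twisted homogeneous coordinate ring, provided that it is \emph{strongly
noetherian}, that is, stays noetherian when tensored with any commutative
noetherian algebra. They asked what survives under the ordinary noetherian
hypothesis \cite[Remark 4.7]{RZ}, and they also studied the growth of
$R[t^{\pm1};\sigma]$ itself \cite[Theorem 1.6]{RZ}. In the connected graded
setting, dropping the strong noetherian property admits the na\"ive blowups
of \cite{Ro1,KRS}, which are still finitely presented. For the skew Laurent
rings themselves, even this property can be lost. Throughout, noetherian
means left and right noetherian.

\begin{theorem}
\label{main}
Let $k$ be any field. There is a commutative $k$-algebra $R$ with an
automorphism $\sigma$ such that $T=R[t^{\pm1};\sigma]$ has the following
properties.
\begin{enumerate}
\item $T$ is affine, and $T\otimes_k k'$ is a noetherian domain for every
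field extension $k'/k$.
\item $T$ has finite Gelfand-Kirillov dimension and finite global dimension.
If $k$ has characteristic zero, then $T$ is simple.
\item $T$ is not finitely presented.
\end{enumerate}
\end{theorem}

In characteristic zero the example is easy to write down. Let $\sigma$ be
the automorphism of $k(x_1,y_1,x_2,y_2)$ which multiplies the four variables
by $2,3,5,7$. Then one may take for $T$ the subalgebra of
$k(x_1,y_1,x_2,y_2)[t^{\pm1};\sigma]$ generated by
\begin{equation}
\label{explicit}
t^{\pm1},\quad x_1^{\pm1},\ y_1^{\pm1},\ x_2^{\pm1},\ y_2^{\pm1},\quad
z_1=\frac{y_1-1}{x_1-1},\quad z_2=\frac{y_2-1}{x_2-1}.
\end{equation}
We will see that no finite set of relations of $T$ forces $z_1$ to commute
with all of the conjugates $t^mz_2t^{-m}$.

\begin{corollary}
\label{maincor}
\leavevmode
\begin{enumerate}
\item There is a finitely generated noetherian ring which is not finitely
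presented as a ring.
\item Over every field $k$ there is an affine noetherian domain $T$ with
$\GK T<\infty$ such that $T$ is not strongly noetherian,
$T\otimes_kT^{\op}$ is not noetherian, and $T$ has no exhaustive filtration
$k=F_0\subset F_1\subset\cdots$ with noetherian associated graded ring.
\end{enumerate}
\end{corollary}

The individual phenomena in part (2) have earlier instances. Noetherian
graded algebras which are not strongly noetherian, or whose tensor product
is not noetherian, appear in \cite{Ro1,Ro2}. Those constructions require a
point with an infinite orbit, so they are unavailable over finite fields.
The examples in \cite{SZ} without noetherian filtrations have exponential
growth.

Finite generation and finite presentation begin a hierarchy of conditions.
An algebra $T$ is of \emph{type $\FP_n$} if the $T\otimes_kT^{\op}$-module
$T$ has a projective resolution which is finitely generated in degrees
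$\leq n$. Affine algebras are of type $\FP_1$, and finitely presented ones
are of type $\FP_2$. The noetherian property does not collapse this
hierarchy at any level.

\begin{theorem}
\label{mainFP}
For every field $k$ and every $n\geq1$ there is a $k$-algebra satisfying
Theorem~\ref{main}(1) and (2) which is of type $\FP_n$ but not of type
$\FP_{n+1}$. For $n\geq2$ it is finitely presented.
\end{theorem}

The construction combines two older ideas. The first is the infinite affine
blowup of Artin, Small and Zhang \cite{ASZ}, which is noetherian when the
points blown up are critically dense. The second is the construction of
Stallings and Bieri \cite{St,Bi} in group theory, in which one passes to the
kernel of a map from a direct product onto $\mb Z$. Accordingly, we blow up
each of $r$ surfaces along an orbit of an automorphism, form the tensor
product $R$ of the resulting rings, and let the kernel of the sum map
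$\mb Z^r\to\mb Z$ act on it.

The main point is to make $R$ noetherian. This is not formal, since the
tensor square of a single factor is never noetherian. In
Theorem~\ref{noeth} we show that it is enough for the $r$ orbits to be
\emph{independent}, a condition which we then check with the Mordell-Lang
theorem. Over a finite field every closed point is periodic, so a further
step is needed. There we blow up sections of a family of surfaces over a
curve, after deleting all closed points of these sections by removing
finitely many orbits of divisors. That one orbit of denominators can remove
infinitely many primes is an idea familiar from work of Irving \cite{Ir} on
the Nullstellensatz.

Our method depends on the failure of the strong noetherian property (see
Remark~\ref{strong}), and it leaves the following open.

\begin{question}
Is every affine strongly noetherian algebra finitely presented?
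\end{question}

\section{Blowing up an orbit}
\label{sec2}

In this section and the next, all rings are commutative. We fix a base ring
$B$, which is either $k$ or the coordinate ring of a nonempty open subset of
the line $\spec k[q]$, and we write $K=\Frac B$. An unadorned $\otimes$ is
taken over $B$. For the results in characteristic zero only $B=k$ is needed.

Let $W$ be an integral separated $B$-scheme of finite type, with a
$B$-automorphism $\sigma$ and a nonempty affine open subset $V$. Put
\begin{equation}
\label{defS}
S^{(N)}=\mc O\Big(\bigcap_{|n|\leq N}\sigma^nV\Big),\qquad
S=\bigcup_{N\geq0}S^{(N)}.
\end{equation}
We let $\sigma$ act on $S$ by $a\mapsto a\circ\sigma^{-1}$. Since $W$ is
separated, the open sets in \eqref{defS} are affine, and $S$ is generated by
the translates of $\mc O(V)$. Every ideal of $S^{(N)}$ is extended from
$\mc O(V)$. The same is then true for $S$, so $S$ is noetherian. The local
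rings of $S$ are local rings of $V$.

\begin{definition}
\label{marked}
A \emph{marked surface} over $B$ consists of $(W,\sigma,V)$ as above and two
elements $g,f\in S$, subject to the following conditions.
\begin{enumerate}
\item $W$ is smooth over $B$, and $W_K$ is a geometrically integral surface.
\item The ideal $\mf m=(g,f)$ satisfies $S/\mf m=K$ as a $B$-algebra.
\item $\sigma^n(g)\notin\mf m$ for all $n\neq0$.
\end{enumerate}
We write $g_n,f_n,\mf m_n$ for the images of $g,f,\mf m$ under $\sigma^n$,
and $w_n\in W(K)$ for the point defined by the maximal ideal $\mf m_n$.
\end{definition}

Fix a marked surface. Its \emph{blowup ring} is
\[
R=S[z_n:n\in\mb Z]/(g_nz_n-f_n:n\in\mb Z).
\]
Thus $R$ is the tensor product over $S$ of the rings $S[z_n]/(g_nz_n-f_n)$,
which we denote by $S\{z_n\}$. We extend $\sigma$ to $R$ by
$\sigma(z_n)=z_{n+1}$.

\begin{lemma}
\label{local}
Let $\mf q$ be a prime of $S$.
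\begin{enumerate}
\item If $\mf q\neq\mf m_n$, then $S\{z_n\}_{\mf q}=S_{\mf q}[g_n^{-1}]$.
\item If $\mf q=\mf m_n$, then $R_{\mf q}=S\{z_n\}_{\mf q}$. If $\mf q$ is
none of the $\mf m_n$, then $R_{\mf q}$ is a localization of $S_{\mf q}$.
\item The rings $S\{z_n\}$ and $R$ embed in $\Frac S$, and so are flat over
$B$. Each local ring of $R$ is a localization of a smooth $B$-algebra.
\item $\mf m_nR=g_nR$, and $R/g_nR$ is the polynomial ring $K[z_n]$. In this
factor ring the image of $z_m$ lies in $K$ for $m\ne n$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\mf q\neq\mf m_n$, then $g_n$ or $f_n$ is a unit of $S_{\mf q}$. In
either case $g_n$ is a unit of $S\{z_n\}_{\mf q}$, which gives (1). Part (2)
follows, since $g_m$ is a unit at $\mf m_n$ for $m\neq n$. The ring
$S_{\mf m_n}$ is the local ring of a smooth surface over $K$ at a rational
point, with regular parameters $g_n,f_n$. Hence $S\{z_n\}_{\mf m_n}$ is a
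standard chart of the blowup of that point. Thus $S\{z_n\}$ and $R$ are
torsionfree of rank one over $S$, and (3) follows. Part (4) is immediate
from (2).
\end{proof}

The next lemma is a relative form of the criterion in \cite{ASZ} for an
infinite affine blowup to be noetherian.

\begin{lemma}
\label{criterion}
Let $A$ be a noetherian $S$-algebra. Assume that for each prime $\mf p$ of
$A$, the $S$-module $(A/\mf p)_{\mf m_n}$ is flat for all but finitely many
$n$. Then $A\otimes_SR$ is noetherian.
\end{lemma}

\begin{proof}
By Cohen's theorem it suffices to show that each prime $P$ of $A\otimes_SR$
is finitely generated. If $g_n\in P$ for some $n$, this is clear, since
$(A\otimes_SR)/(g_n)=(A/\mf m_nA)[z_n]$ is noetherian.

Suppose then that $P$ contains no $g_n$. Let $\mf p$ be the contraction of
$P$ to $A$, and put $C=A/\mf p$. We must show that the image $\overline P$
of $P$ in $C\otimes_SR$ is finitely generated. Inverting all of the $g_n$
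turns $C\otimes_SR$ into the domain $C'=C[g_n^{-1}:n\in\mb Z]$. The prime
$\overline P$ survives in $C'$ and contracts to zero in $C$. Therefore
\[
\overline P=\ker(C\otimes_SR\to C').
\]

Let $I_n$ be the $g_n$-power torsion ideal of the noetherian ring
$C_n=C\otimes_SS\{z_n\}$, so that $C_n/I_n\subset C[g_n^{-1}]$. By
Lemma~\ref{local}(1), $I_n$ is supported over $\mf m_n$. Since $g_n$ is a
nonzerodivisor of $S\{z_n\}$, we have $I_n=0$ whenever $C_{\mf m_n}$ is flat
over $S$. So the $I_n$ together generate a finitely generated ideal
$I\subset\overline P$.

The ring $(C\otimes_SR)/I$ is the tensor product over $C$ of the rings
$C_n/I_n$. After localizing at a prime of $S$, all but at most one of these
factors become localizations of $C$, by Lemma~\ref{local}(1). The tensor
product thus becomes a localization of a single domain $C_n/I_n$. It follows
that every $g_m$ is a nonzerodivisor on $(C\otimes_SR)/I$, so this ring
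embeds in $C'$. Hence $\overline P=I$.
\end{proof}

\section{Independent orbits}
\label{sec3}

Suppose now that we are given $r$ marked surfaces over $B$. We distinguish
their data by a first subscript $s\in\{1,\dots,r\}$, writing $S_s$, $R_s$,
$w_{s,n}$ and so on. For a nonempty subset $J\subset\{1,\dots,r\}$ put
$S_J=\bigotimes_{s\in J}S_s$. This is the ring \eqref{defS} for the product
over $B$ of the triples $(W_s,\sigma_s,V_s)$ with $s\in J$, so it is a
noetherian domain. A tuple $\mathbf n=(n_s)\in\mb Z^J$ determines a point
$w_{\mathbf n}=(w_{s,n_s})_{s\in J}$, and a maximal ideal
$\mf m_{\mathbf n}\subset S_J$ with residue field $K$. We set
\[
\mu(\mathbf n)=\min_{s\in J}|n_s|.
\]

\begin{definition}
\label{indep}
The marked surfaces are \emph{independent} if, for each proper closed subset
$Y$ of $\prod_s(W_s)_K$, the function $\mu$ is bounded on
$\{\mathbf n\in\mb Z^r: w_{\mathbf n}\in Y\}$.
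\end{definition}

For $r=1$ this says that the orbit is critically dense in the sense of
\cite{ASZ}. By taking preimages under projections, one sees that any
nonempty subfamily of an independent family is independent.

\begin{theorem}
\label{noeth}
If the marked surfaces are independent, then
$R=R_1\otimes\dots\otimes R_r$ is noetherian.
\end{theorem}

\begin{proof}
For $0\leq p\leq r$ put
\[
A_p=S_1\otimes\dots\otimes S_p\otimes R_{p+1}\otimes\dots\otimes R_r.
\]
We prove the following two statements by descending induction on $p$.
\begin{enumerate}
\item[(a$_p$)] $A_p$ is noetherian.
\item[(b$_p$)] Let $M$ be a finitely generated module over a finitely
generated $A_p$-algebra, and let $\emptyset\neq J\subset\{1,\dots,p\}$. Then
$M_{\mf m_{\mathbf n}}$ is flat over $S_J$ for all $\mathbf n\in\mb Z^J$
with $\mu(\mathbf n)\gg0$.
\end{enumerate}
The theorem is (a$_0$).

\emph{Step 1}. We have already noted (a$_r$). In (b$_r$), the algebra and
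the module are finitely presented. So for some $N$ they are obtained by base
change from a finitely generated algebra over $\bigotimes_sS_s^{(N)}$ and a
finitely generated module $M'$ over it. This algebra is of finite type over
the noetherian domain $S_J^{(N)}=\bigotimes_{s\in J}S_s^{(N)}$. By generic
flatness, there is $0\neq h\in S_J^{(N)}$ such that $M'[h^{-1}]$ is flat
over $S_J^{(N)}$. The base change does not alter local rings, so $M[h^{-1}]$
is flat over $S_J$. By independence, $h\notin\mf m_{\mathbf n}$ when
$\mu(\mathbf n)\gg0$. This proves (b$_r$).

\emph{Step 2}. Assume (a$_p$) and (b$_p$), where $p\geq1$. We have
$A_{p-1}=A_p\otimes_{S_p}R_p$. Thus (a$_{p-1}$) follows from
Lemma~\ref{criterion} and the case $J=\{p\}$ of (b$_p$).

\emph{Step 3}. Let $M$ and $J$ be as in (b$_{p-1}$), and put
$J'=J\cup\{p\}$. By (a$_{p-1}$), the algebra and the module in question are
finitely presented, and their presentations involve only the $z_{p,j}$ with
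$|j|\leq N$, for some $N$. So there is a finitely generated module $M_N$
over a finitely generated $A_p$-algebra such that
\[
M=M_N\otimes_{S_p}\bigotimes_{|j|>N}S_p\{z_{p,j}\},
\]
all tensor products in this formula being over $S_p$. By (b$_p$), there is
$N'\geq N$ such that
\begin{equation}
\label{flat1}
(M_N)_{\mf m_{(\mathbf n,j)}}\text{ is flat over }S_{J'}
\quad\text{if }\mu(\mathbf n)>N'\text{ and }|j|>N'.
\end{equation}
Let $M_{N'}$ be the tensor product of $M_N$ with the factors for
$N<|j|\leq N'$. A second application of (b$_p$) gives $N''\geq N'$ such that
\begin{equation}
\label{flat2}
(M_{N'})_{\mf m_{\mathbf n}}\text{ is flat over }S_J
\quad\text{if }\mu(\mathbf n)>N''.
\end{equation}

Fix $\mathbf n\in\mb Z^J$ with $\mu(\mathbf n)>N''$. It suffices to prove
that $M_{\mf Q}$ is flat over $S_J$ for each prime $\mf Q$ of $S_{J'}$ with
$\mf Q\cap S_J\subset\mf m_{\mathbf n}$. If $\mf Q\cap S_p$ is not one of
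the $\mf m_{p,j}$ with $|j|>N'$, then $M_{\mf Q}$ is a localization of
$(M_{N'})_{\mf Q}$ by Lemma~\ref{local}(1), and \eqref{flat2} applies.

Otherwise $\mf Q\cap S_p=\mf m_{p,j}$ with $|j|>N'$. The ring
$S_{J'}/\mf m_{p,j}S_{J'}=S_J\otimes K$ is a localization of $S_J$, and so
$\mf Q\subset\mf m_{(\mathbf n,j)}$. By Lemma~\ref{local},
\[
M_{\mf Q}=(M_N)_{\mf Q}\otimes_{S_p}S_p\{z_{p,j}\}.
\]
By \eqref{flat1} this module is flat over $S_J\otimes S_p\{z_{p,j}\}$. That
ring is flat over $S_J$, because $S_p\{z_{p,j}\}$ is flat over $B$. This
proves (b$_{p-1}$).
\end{proof}

\begin{corollary}
\label{stable}
In the situation of Theorem~\ref{noeth}, $R\otimes_kk'$ is a noetherian
domain of finite global dimension for every field extension $k'/k$.
\end{corollary}

\begin{proof}
Since the $R_s$ are flat over $B$, the ring $R$ embeds in the function field
of $\prod_s(W_s)_K$. This is a regular extension of $K$, hence of $k$, so
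$R\otimes_kk'$ is a domain. By Lemma~\ref{local}(3), the local rings of $R$
are localizations of smooth $k$-algebras. Thus the local rings of
$R\otimes_kk'$ are regular, of dimension at most $2r+1$. It remains to show
that each prime $P$ of $R\otimes_kk'$ is finitely generated.

The residue field $F$ of $P\cap R$ is finitely generated over $k$, and $P$
is the preimage of an ideal $I$ of the noetherian ring $F\otimes_kk'$. We
may write $I=I_1\otimes_{k_1}k'$, where $k_1\subset k'$ is a finitely
generated extension of $k$ and $I_1\subset F\otimes_kk_1$. Then
$P=P_1\otimes_{k_1}k'$, where $P_1$ is the preimage of $I_1$ in
$R\otimes_kk_1$. This last ring is a localization of a finitely generated
$R$-algebra, so $P_1$ is finitely generated.
\end{proof}

\section{Presentations of the skew group ring}
\label{sec4}

We now introduce the noncommutative rings, and determine their finiteness
properties. The following notation is in force for the whole section.

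\begin{hypothesis}
\label{hyp}
Fix $r\geq2$ independent marked surfaces over $B$. Let $W=\prod_sW_s$ and
$V=\prod_sV_s$, the products being over $B$, and let $S=\bigotimes_sS_s$ and
$R=\bigotimes_sR_s$. The automorphisms $\sigma_s$ define an action of
$\mb Z^r$ on $W$, $S$ and $R$. Put
\[
\Lambda=\{(n_s)\in\mb Z^r:\textstyle\sum_sn_s=0\},
\]
and let $T=R*\Lambda$ be the skew group ring.
\end{hypothesis}

The relevant feature of $\Lambda$ is that it maps onto $\mb Z^J$ for every
proper subset $J$ of $\{1,\dots,r\}$, but has infinite index in $\mb Z^r$.

\begin{lemma}
\label{basic}
$T$ is an affine $k$-algebra, and $T\otimes_kk'$ is a noetherian domain of
finite global dimension for every field extension $k'/k$.
\end{lemma}

\begin{proof}
Since $\Lambda$ maps onto each coordinate, $T$ is generated by $\mc O(V)$,
the elements $z_{s,0}$, and $\Lambda$. The ring $T\otimes_kk'$ is an
iterated skew Laurent extension of $R\otimes_kk'$, so the rest follows from
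Corollary~\ref{stable} and \cite[Theorems 1.4.5 and 7.5.3]{MR}.
\end{proof}

When $r=2$ we have $T=R[t^{\pm1};\sigma]$ with
$\sigma=\sigma_1\otimes\sigma_2^{-1}$. This case admits a short direct
argument, which we give first.

\begin{proposition}
\label{notfp}
If $r=2$, then $T\otimes_kk'$ is not finitely presented over $k'$ for any
field extension $k'/k$.
\end{proposition}

\begin{proof}
We write the proof for $k'=k$; in general one replaces $K$ by
$K\otimes_kk'$. Let $\mc A$ consist of $z_1=z_{1,0}$, $z_2=z_{2,0}$ and a
finite generating set of $\mc O(V)$. Let $F$ be the free algebra on symbols
$a^{(n)}$ with $a\in\mc A$ and $n\in\mb Z$, and let $\tau$ be its
automorphism $a^{(n)}\mapsto a^{(n+1)}$. Define a surjection
$\pi\colon F\to R$ by $a^{(n)}\mapsto\sigma^n(a)$. It extends to a
$\mb Z$-graded surjection from the affine algebra $F[t^{\pm1};\tau]$ onto
$T$.

Suppose that $T$ is finitely presented. Then the kernel of this surjection
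is generated by finitely many homogeneous elements, which we may take to
have degree $0$. So $\ker\pi$ is generated as an ideal of $F$ by the
$\tau$-translates of finitely many elements. Choose $m$ so large that none
of these translates involves both $z_1^{(0)}$ and $z_2^{(m)}$.

By Lemma~\ref{local}(4), factoring out $\mf m_{1,0}$ and $\mf m_{2,-m}$
gives a map $\epsilon\colon R\to K[u,v]$, where $u$ and $v$ are the images
of $z_{1,0}$ and $z_{2,-m}$. The composite $\epsilon\pi$ sends $z_1^{(0)}$
to $u$, sends $z_2^{(m)}$ to $v$, and sends every other symbol into $K$. The
same assignment of symbols defines a map to the free $K$-algebra,
\[
\theta\colon F\to K\langle u,v\rangle.
\]
Each of our generators of $\ker\pi$ is sent by $\theta$ into $K[u]$ or
$K[v]$. Both of these embed in $K[u,v]$, where the image of the generator is
zero. Hence $\theta(\ker\pi)=0$. But $[z_1^{(0)},z_2^{(m)}]\in\ker\pi$ is
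sent to $uv-vu\neq0$, a contradiction.
\end{proof}

For general $r$ we will construct a resolution of the bimodule $T$. A module
over a ring is of type $\FP_n$, where $0\le n\le\infty$, if it has a
projective resolution which is finitely generated in degrees $\leq n$. We
use the following standard fact \cite[Proposition 1.4]{Bi}: given an exact
sequence $0\to M'\to M\to M''\to0$ with $M$ of type $\FP_\infty$, and
$n\geq1$,
\begin{equation}
\label{shift}
M''\text{ is of type }\FP_n\iff M'\text{ is of type }\FP_{n-1}.
\end{equation}

\begin{lemma}
\label{onefactor}
Fix $s$, and put $E_s=R_s\otimes R_s$ and $D_s=R_s\otimes_{S_s}R_s$. There
is an exact sequence of $E_s$-modules
\begin{equation}
\label{twoterm}
0\to\bigoplus_{n\in\mb Z}N_{s,n}\to D_s\to R_s\to0,
\end{equation}
compatible with $\sigma_s$, in which $\sigma_s(N_{s,n})=N_{s,n+1}$. The
modules $D_s$ and $N_{s,n}$ are flat over $B$ and of type $\FP_\infty$ over
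$E_s$, and each $N_{s,n}$ is a nonzero vector space over $K$.
\end{lemma}

\begin{proof}
We drop the subscript $s$ in this proof. The map $D\to R$ is multiplication.
By Lemma~\ref{local}(2), at a prime of $S$ other than the $\mf m_n$ it is an
isomorphism, and $R$ is flat over $S$. After localizing at $\mf m_n$, the
$S$-module $R$ has the flat resolution
\[
0\to S[Z]\xrightarrow{\,g_nZ-f_n\,}S[Z]\to R\to0.
\]
In $R[Z]$ the element $g_nZ-f_n=g_n(Z-z_n)$ is a nonzerodivisor. It follows
that $\Tor_i^S(R,R)=0$ for $i>0$, and that $D=R[Z]/(g_n(Z-z_n))$ at
$\mf m_n$. There the kernel of $D\to R$ is generated by $Z-z_n$ and is
isomorphic to $(R/g_nR)[Z]$.

Let $N_n$ be the submodule of $D$ generated by $1\otimes z_n-z_n\otimes1$.
It is killed by $g_n$, hence by $\mf m_n$. The local computation now gives
\eqref{twoterm}, together with an isomorphism
\[
N_n\cong(R/g_nR)\otimes(R/g_nR)=K[z_n,Z].
\]
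In particular $N_n$ is flat over $B$, and hence so is $D$. Since $R/g_nR$ is
flat over $B$, the Koszul complex on $g_n\otimes1$ and $1\otimes g_n$ is a
resolution of $N_n$ over $E$.

Finally, $S\otimes S$ is noetherian, being of the form \eqref{defS}. Choose
a resolution of $S$ by finitely generated projective $S\otimes S$-modules.
Its base change to $E$ has homology $\Tor^S_*(R,R)$, because $R$ and $S$ are
flat over $B$. So the base change is a resolution of $D$.
\end{proof}

\begin{theorem}
\label{FP}
For every field extension $k'/k$, the $k'$-algebra $T\otimes_kk'$ is of type
$\FP_{r-1}$ but not of type $\FP_r$.
\end{theorem}

\begin{proof}
Let $E=R\otimes R=\bigotimes_sE_s$, with the diagonal action of $\Lambda$.
We regard each sequence \eqref{twoterm} as a resolution of $R_s$ of length
one, and tensor these together over $B$. By flatness we obtain an exact
sequence of $E*\Lambda$-modules
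\begin{equation}
\label{res}
0\to M_r\to\dots\to M_1\to M_0\to R\to0,
\end{equation}
where
\[
M_p=\bigoplus_{|J|=p}\ \bigoplus_{\mathbf n\in\mb Z^J}M_{J,\mathbf n},
\qquad
M_{J,\mathbf n}=\bigotimes_{s\in J}N_{s,n_s}\otimes
\bigotimes_{s\notin J}D_s.
\]
Tensoring resolutions shows that each $M_{J,\mathbf n}$ is of type
$\FP_\infty$ over $E$.

Suppose that $|J|<r$. Then $\Lambda$ acts transitively on $\mb Z^J$, with
some stabilizer $\Lambda_J$, and $\bigoplus_{\mathbf n}M_{J,\mathbf n}$ is
induced from the $E*\Lambda_J$-module $M=M_{J,\mathbf 0}$. The group
$\Lambda_J$ is free abelian of finite rank. Tensoring the Koszul resolution
of its trivial module with $M$ gives a finite resolution of $M$ by finite
direct sums of copies of $(E*\Lambda_J)\otimes_EM$. By \eqref{shift}, $M$ is
of type $\FP_\infty$ over $E*\Lambda_J$. Hence $M_0,\dots,M_{r-1}$ are of
type $\FP_\infty$ over $E*\Lambda$. On the other hand, $\Lambda$ has
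infinitely many orbits on $\mb Z^r$. So $M_r$ is an infinite direct sum of
nonzero $E*\Lambda$-modules.

Embed $E*\Lambda$ in $T\otimes T^{\op}$ by
$\lambda\mapsto\lambda\otimes\lambda^{-1}$. The larger ring is free over the
smaller, with basis $\{\lambda\otimes1:\lambda\in\Lambda\}$, and the module
induced from $R$ is $T$. Inducing \eqref{res} gives an exact sequence
\[
0\to M'_r\to\dots\to M'_0\to T\to0.
\]
Here $M'_r$ is an infinite direct sum of nonzero modules, and the other
$M'_p$ are of type $\FP_\infty$ over $T\otimes T^{\op}$. They are also of
type $\FP_\infty$ over $T\otimes_kT^{\op}$. Indeed, if $B\neq k$ then
$T\otimes T^{\op}$ is the factor ring of $T\otimes_kT^{\op}$ by the central
nonzerodivisor $q\otimes1-1\otimes q$. It is therefore of type $\FP_\infty$
over that ring, and \eqref{shift} applies.

All of these properties persist after tensoring with $k'$. By \eqref{shift},
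$T\otimes_kk'$ is of type $\FP_{r-1}$, and it is not of type $\FP_r$ because
$M'_r\otimes_kk'$ is not finitely generated.
\end{proof}

To show that $T$ is finitely presented when $r\geq3$, we need a remark on
centralizers. Let $C\subset C'$ be commutative rings with
$C'\otimes_CC'=C'$, as happens for an open immersion of affine schemes, and
for $\mc O(V)\subset S$. If $C'$ maps to a ring $P$, then $C$ and $C'$ have
the same centralizer in $P$. Indeed, if $u$ commutes with $C$, then the map
$a\otimes b\mapsto aub$ is well defined on $C'\otimes_CC'$, where
$c\otimes1=1\otimes c$ for all $c\in C'$.

\begin{proposition}
\label{isfp}
If $r\geq3$, then $T$ is finitely presented.
\end{proposition}

\begin{proof}
\emph{Step 1}. We show that $S*\Lambda$ is finitely presented. Let $\Sigma$
be a finite symmetric generating set of $\Lambda$ containing the identity.
Put $C_0=\mc O(V)$ and $C_1=\mc O(\bigcap_{\lambda\in\Sigma}\lambda V)$.
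Let $P_0$ be the free product of $C_1$ and $k\Lambda$, modulo the relations
$\lambda a\lambda^{-1}=\lambda(a)$ for $\lambda\in\Sigma$ and $a$ in a
finite generating set of $C_0$. This algebra is finitely presented, and it
maps to $S*\Lambda$.

For $\lambda\in\Sigma$, both $C_0$ and $\lambda C_0\lambda^{-1}$ have the
same centralizer in $P_0$ as $C_1$. So all $\Lambda$-conjugates of $C_0$
have the same centralizer, and they generate a commutative $\Lambda$-stable
subalgebra $S'$, which contains the image of $C_1$. By the relations, the
morphism $\spec S'\to V\subset W$ commutes with $\Sigma$, hence with
$\Lambda$. It therefore factors through every finite intersection of
$\Lambda$-translates of $V$. Since $\Lambda$ maps onto each coordinate, this
gives an equivariant map $S\to S'$ extending $C_1\to S'$. The resulting map
$S*\Lambda\to P_0$ is inverse to the given one.

\emph{Step 2}. Let $P$ be obtained from $S*\Lambda$ by adjoining generators
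$\zeta_1,\dots,\zeta_r$, with finitely many relations expressing that
\begin{enumerate}
\item $\zeta_s$ commutes with $C_0$ and with the subgroup
$\{\lambda\in\Lambda:\lambda_s=0\}$;
\item $g_{s,0}\zeta_s=f_{s,0}$;
\item $\zeta_1,\dots,\zeta_r$ commute with one another.
\end{enumerate}
There is a map $P\to T$ with $\zeta_s\mapsto z_{s,0}$. By (1), $\zeta_s$
commutes with all of $S$, and $\zeta_{s,n}=\lambda\zeta_s\lambda^{-1}$
depends only on $n=\lambda_s$. These elements commute with $S$ and satisfy
$g_{s,n}\zeta_{s,n}=f_{s,n}$.

We claim that they also commute with one another. For $s\neq s'$ this
follows from (3), since $\Lambda$ maps onto $\mb Z^{\{s,s'\}}$ when
$r\geq3$. For $n\neq m$, the commutator $c=[\zeta_{s,n},\zeta_{s,m}]$ is
killed by $g_{s,n}$ and by $g_{s,m}$. Hence it is also killed by
$f_{s,n}=\zeta_{s,n}g_{s,n}$. These three elements generate the unit ideal
of $S$, by Definition~\ref{marked}(3). So $c=0$, proving the claim. Thus
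$z_{s,n}\mapsto\zeta_{s,n}$ defines an equivariant map $R\to P$, and so a
map $T\to P$ inverse to the one above.
\end{proof}

\begin{remark}
\label{strong}
Let $R'$ be any commutative $k$-algebra with an action of $\Lambda$, and let
$T'=R'*\Lambda$. If $T'$ is strongly noetherian, then so is $R'$, because
$T'$ is free over $R'$. Then $R'\otimes_kR'$ is noetherian, and hence so is
$T'\otimes_k(T')^{\op}=(R'\otimes_kR')*(\Lambda\times\Lambda)$. In
particular $T'$ is of type $\FP_n$ for all $n$. So by Theorem~\ref{FP} none
of our rings $T\otimes_kk'$ is strongly noetherian.
\end{remark}

\section{Marked surfaces over the prime fields}
\label{sec5}

It remains to produce independent marked surfaces, and by the results above
it is enough to do this over $\mb Q$ and $\mb F_p$. We use two cases of the
Mordell-Lang theorem, due to Laurent and to Hrushovski respectively.

\begin{theorem}[{\cite{La}, \cite[Theorem 1.1]{Hr}}]
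\label{ML}
Let $G$ be an algebraic group over an algebraically closed field, of one of
the following kinds:
\begin{enumerate}
\item a torus, in characteristic zero;
\item an abelian variety in characteristic $p$, no nonzero abelian
subvariety of which is isogenous to one defined over $\overline{\mb F}_p$.
\end{enumerate}
If an irreducible closed subset $Y\subset G$ meets a finitely generated
subgroup in a dense subset of $Y$, then $Y$ is a coset of a connected
algebraic subgroup.
\end{theorem}

In our examples $G=\prod_s(W_s)_{\overline K}$ will be such a group, and the
points $w_{\mathbf n}$ will lie in a finitely generated subgroup. If
independence fails, then some sequence of points $w_{\mathbf n}$ with
$\mu(\mathbf n)\to\infty$ is not dense in $G$. One of the irreducible
components of its closure contains infinitely many terms. Thus, by
Theorem~\ref{ML}, to prove independence it suffices to show that
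\begin{equation}
\label{coset}
\mu\text{ is bounded on }\{\mathbf n:w_{\mathbf n}\in Y\}
\text{ for each coset $Y$ of a proper connected subgroup.}
\end{equation}

\begin{proposition}
\label{char0}
Let $k=B=\mb Q$, and let $c_1,d_1,\dots,c_r,d_r\in\mb Q^\times$ be
multiplicatively independent. Let
$W_s=V_s=\spec\mb Q[x_s^{\pm1},y_s^{\pm1}]$, let $\sigma_s$ be translation
by $(c_s,d_s)$, and let $g_s=x_s-1$ and $f_s=y_s-1$. These data define $r$
independent marked surfaces.
\end{proposition}

\begin{proof}
Here $w_{s,n}=(c_s^n,d_s^n)$, and the conditions of Definition~\ref{marked}
are clear. On a coset $Y$ as in \eqref{coset}, some nontrivial character
$\prod_sx_s^{a_s}y_s^{b_s}$ is constant. By multiplicative independence, all
of the integers $a_sn_s$ and $b_sn_s$ are constant for $w_{\mathbf n}\in Y$.
So some $n_s$ is constant.
\end{proof}

Over $\mb F_p$ we take $K=\mb F_p(q)$. The ring $B$ has to be affine, and
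yet Definition~\ref{marked}(2) asks that $S/\mf m$ be the whole field $K$.
We arrange this by means of the polynomial
\[
e(n)=(2n+1)(3n+1).
\]
It takes neither of the values $0$, $-1$ on $\mb Z$. However, it has a root
modulo every positive integer $N$: write $N=2^aN'$ with $N'$ odd, and solve
$3n+1\equiv0\pmod{2^a}$ and $2n+1\equiv0\pmod{N'}$ simultaneously.

\begin{proposition}
\label{charp}
Let $k=\mb F_p$. For every $r$ there are $r$ independent marked surfaces
over the coordinate ring $B$ of a nonempty open subset of
$\spec\mb F_p[q]$.
\end{proposition}

\begin{proof}
\emph{Step 1}. We first choose elliptic curves $E_1,\dots,E_r$ over $K$,
with nonconstant $j$-invariants, pairwise non-isogenous over $\overline K$,
and with points $Q_s\in E_s(K)$ of infinite order. The curve
$Y^2+XY=X^3-u^{p+1}$ has positive rank over $\mb F_p(u)$
\cite[Theorem 1.5]{Ul}, and its $j$-invariant has a pole at $u=0$.
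Substituting $u=q^m-1$ with $p\nmid m$, we get curves over $K$ of positive
rank whose $j$-invariants have at least $m$ distinct geometric poles. The
poles of $j$ are the places without potentially good reduction, so they are
invariant under isogeny over $\overline K$. Hence a suitable choice of $r$
values of $m$ gives the required curves.

Choose $B$ so that the Weierstrass equation of each $E_s$ defines an
elliptic curve $\mc E_s$ over $B$, on which the sections $O$, $Q_s$ and
$-Q_s$ are pairwise disjoint.

\emph{Step 2}. Fix $s$ and drop it from the notation. Let $U$ be the
complement in $\mc E$ of the sections $O$ and $-Q$. It is affine. If $X$ is
the first Weierstrass coordinate, then $\varphi=X-X(Q)$ has divisor
$(Q)+(-Q)-2(O)$, so it generates the ideal of the section $Q$ in $U$. Define
\begin{gather*}
W=\mc E\times_B\mc E,\qquad V=U\times_BU,\qquad
g=\varphi(x),\qquad f=\varphi(y),\\
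\sigma(x,y)=(x+3Q,\ y+4x+7Q).
\end{gather*}
By induction,
\begin{equation}
\label{iterate}
\sigma^n(x,y)=\big(x+3nQ,\ y+4nx+(6n^2+n)Q\big)\qquad(n\in\mb Z).
\end{equation}
The functions $g,f$ cut out the section $w_0=(Q,Q)$ of $V$, whose translates
are
\[
w_n=\big((3n+1)Q,\ e(n)Q\big).
\]
Thus $S/\mf m$ is the localization of $B$ whose spectrum consists of the
points $v$ with $w_n(v)\in V$ for all $n$. The generic point has this
property, since $Q$ has infinite order and neither $3n+1$ nor $e(n)$ is ever
$0$ or $-1$. A closed point $v$ has finite residue field, so $Q(v)$ has some
finite order $N$. If $N$ divides $e(n)$, then the second coordinate of
$w_n(v)$ is $O$, and $w_n(v)\notin V$. Hence $S/\mf m=K$. Also
$g(w_n)\neq0$ for $n\neq0$, which gives Definition~\ref{marked}(3). So we
have a marked surface.

\emph{Step 3}. The group $G=\prod_sE_s^2$ is as in Theorem~\ref{ML}(2). Let
$Y$ be a coset of a proper abelian subvariety. By Poincar\'e reducibility,
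some nonzero homomorphism $G\to E_s$ is constant on $Y$. The curves are
pairwise non-isogenous, and $\operatorname{End}E_s=\mb Z$ because $j(E_s)$
is transcendental. So this homomorphism is $ax_s+by_s$ for integers $a,b$,
not both zero. For $w_{\mathbf n}\in Y$ the integer $a(3n_s+1)+be(n_s)$ is
then constant, which leaves at most two values for $n_s$. This proves
\eqref{coset}.
\end{proof}

Next we bound the growth. For the algebra \eqref{explicit},
\cite[Theorem 1.6(2)]{RZ} applied to $\mb P^4$ already gives
$\GK T\leq5+4=9$. A cruder argument covers all of our examples.

\begin{lemma}
\label{growth}
If $T$ is formed from the marked surfaces of Proposition~\ref{char0} or
Proposition~\ref{charp}, then $\GK T<\infty$.
\end{lemma}

\begin{proof}
Let $\mc A\subset R$ be a finite set which generates $T$ together with
$\Lambda$, and let $|\cdot|$ be a word length on $\Lambda$. Let
$u_1,\dots,u_m$ be the coordinates of the tori in the first case. In the
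second case let them be $q$ and the Weierstrass coordinates on all of the
factors. There is a constant $c$ such that each $\lambda(a)$, with
$a\in\mc A$, is a quotient of two polynomials in the $u_i$ of degree at most
$c(1+|\lambda|)^c$. For the tori the degrees are bounded. For the elliptic
curves this follows from \eqref{iterate}, since the division polynomials
express multiplication by $\ell$ by formulas of degree $O(\ell^2)$, and
addition is a fixed rational map.

A word of length $\leq n$ in the generators has the form $b\lambda$, where
$|\lambda|\leq n$ and $b$ is a product of at most $n$ elements $\lambda'(a)$
with $|\lambda'|\leq n$. The number of these elements is bounded by a
polynomial in $n$. The $n$th power of the product of all their denominators
is a common denominator for the elements $b$. The corresponding numerators
are polynomials in the $u_i$ whose degree is bounded by a polynomial in $n$.
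So the words of length $\leq n$ span a space of polynomially bounded
dimension.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorems~\ref{main} and \ref{mainFP}]
Let $k_0$ be the prime field of $k$. Take $r=2$ for Theorem~\ref{main} and
$r=n+1$ for Theorem~\ref{mainFP}. Let $T_0$ be the $k_0$-algebra of
Hypothesis~\ref{hyp}, formed from Proposition~\ref{char0} or
Proposition~\ref{charp}, and let $T=T_0\otimes_{k_0}k$. All of the
assertions except simplicity follow from Lemmas~\ref{basic} and
\ref{growth}, Propositions~\ref{notfp} and \ref{isfp}, and
Theorem~\ref{FP}.

Suppose that $k_0=\mb Q$, and write $S$ and $R$ for the rings obtained by
extending scalars to $k$. Let $I$ be a nonzero ideal of $T$. Choose
$0\neq u=\sum a_\lambda\lambda\in I$ with minimal support, which we may
assume contains the identity. For $b\in R$ the element $bu-ub$ has smaller
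support, so it is zero. Since $\Lambda$ acts faithfully on the domain $R$,
this forces $u\in R$. As $R\subset\Frac S$, it follows that $I\cap S$ is a
nonzero $\Lambda$-stable ideal of the Laurent polynomial ring $S$. An
element of $\Lambda$ with no zero coordinate acts on the monomials of $S$
with pairwise distinct eigenvalues. So $I\cap S$ contains a monomial, and
$I=T$.
\end{proof}

The algebra \eqref{explicit} is the case $r=2$ of this construction, with
$(c_1,d_1,c_2,d_2)=(\frac12,\frac13,5,7)$.

\begin{proof}[Proof of Corollary~\ref{maincor}]
(1) Take $k=\mb F_p$ in Theorem~\ref{main}. A finite presentation of $T$ as
a ring would also be one as an $\mb F_p$-algebra.

(2) Let $T$ be the algebra constructed for Theorem~\ref{main}. It is not of
type $\FP_2$, so $T\otimes_kT^{\op}$ is not noetherian. It is not strongly
noetherian by Remark~\ref{strong}. If $T$ had a filtration as in the
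statement, then the associated graded ring would be connected and
noetherian, hence finitely presented. Lifting its generators and relations
would give a finite presentation of $T$.
\end{proof}

\end{document}
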